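\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ve}{\varepsilon}

\title[Almost every quadratic map with $\lambda_1=\lambda_2$]{Two measures of maximal entropy for almost every quadratic map of $\mathbb{CP}^2$ with equal dynamical degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Lebesgue almost every quadratic rational map of the complex projective plane with topological degree two has exactly two adapted ergodic measures of maximal entropy. One is repelling, the other is of saddle type, and each equidistributes half of the periodic points.
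\end{abstract}

\maketitle

\section{Introduction}

A dominant rational map $f:\CP^2\dashrightarrow\CP^2$ has two dynamical degrees: the growth rate $\lambda_1=\lim\deg(f^n)^{1/n}$ and the number $\lambda_2$ of preimages of a general point. Its entropy is at most $\log\max(\lambda_1,\lambda_2)$ \cite{DS}. If the two degrees differ, one expects a single measure of maximal entropy, which is repelling if $\lambda_2$ is larger and of saddle type if $\lambda_1$ is larger \cite{Gu2}. This is known in the first case \cite{Gu1,DNT}, and under additional hypotheses in the second \cite{DDG,LZ}.

Guedj asked whether the remaining case $\lambda_1=\lambda_2$ always reduces to dimension one through an invariant fibration. Kaschner, P\'erez and Roeder \cite{KPR} gave quadratic counterexamples, and Bedford, Cantat and Kim \cite{BCK} gave counterexamples in dimension three. The authors of \cite{KPR} then asked for the entropy of their maps, whether there is a unique measure of maximal entropy, and whether most periodic points are saddles, repelling or degenerate. Two kinds of examples bear on these questions.
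\begin{enumerate}
\item[a)] The products $(x+1,y^2)$, $(2x,y^2)$ and $(x,y^2)$ have, respectively, no measure of entropy $\log2$, one such measure, and a continuum of them.
\item[b)] Diller, Liu and Roeder \cite{DLR} composed a map having equal algebraic and topological degrees with linear maps close to a projection onto a line. On an open set of such parameters they found exactly two ergodic measures of maximal entropy, both uniformly hyperbolic. They asked whether other behaviors, such as one measure or more than two, also occur in large families.
\end{enumerate}

We settle these questions, for adapted measures, at almost every parameter in degree two. Up to linear conjugacy, a general quadratic map of topological degree two is
\[
f_A=A^{-1}\circ f_0,\qquad f_0[x_0:x_1:x_2]=[x_0^2+x_1x_2:2x_0x_1:2x_0x_2],
\]
with $A\in{\rm GL}(3,\C)$. For very general $A$ it preserves no foliation \cite{DLR}. An invariant probability measure is \emph{adapted} if it integrates the logarithm of the distance to the indeterminate and critical points.

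\begin{theo}\label{MAIN}
For Lebesgue almost every $A$, the map $f=f_A$ has $\lambda_1=\lambda_2=2$, topological entropy $\log2$, and the following properties.
\begin{enumerate}
\item There are exactly two adapted ergodic measures of entropy $\log2$. The first, $\mu_r$, has two positive Lyapunov exponents. The second, $\mu_s$, has one positive and one negative exponent. Both are mixing.
\item The map $f^n$ has $2^{n+1}+1$ fixed points. There is $\chi>0$ such that, if ${\rm Rep}_n$ and ${\rm Sad}_n$ are the repelling and the saddle fixed points with no multiplier of modulus in $[e^{-n\chi},e^{n\chi}]$, then
\[
2^{-n}\sum_{x\in{\rm Rep}_n}\delta_x\to\mu_r,\qquad 2^{-n}\sum_{x\in{\rm Sad}_n}\delta_x\to\mu_s .
\]
\item Every quasi-psh function $\varphi$ is $\mu_r$-integrable, and its average over $f^{-n}(z)$ converges to $\int\varphi\,d\mu_r$ exponentially fast in $L^1(dz)$.
\end{enumerate}
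\end{theo}

Here is the plan of the proof. The usual source of hyperbolicity is a gap between dynamical degrees, and there is none here. We compare instead two families of measures. Backward orbits produce measures invariant under the deck involution of $f$. Forward images of curves produce measures $S\wedge T$, where $T$ is the Green current and $S$ is invariant under pushforward. Call a measure \emph{neutral} if it belongs to both families. We show that a neutral measure forces an explicit function to have the same average on infinitely many cycles, which fails for almost every $A$. A test function therefore separates the two families. Weighting orbits by its Birkhoff sums gives exponential contraction of inverse branches, and this replaces the missing gap.

The comparison is modeled on the invariance principle of Furstenberg, Ledrappier \cite{Le} and Avila--Viana \cite{AV}, and on the dichotomy of \cite{RRTU} for partially hyperbolic diffeomorphisms. No center foliation is available here, so we work with plurisubharmonic functions. Recurrence near the singularities is controlled by averaging over parameters, as in \cite{dTV}, and by heights, which were used for a similar purpose in \cite{JR}. The final counting argument is that of Luo and Zhou \cite{LZ}.

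The exceptional null set contains degenerate maps of interest. In particular, each of the two maps in \cite{KPR} has only one indeterminate point, and Theorem \ref{MAIN} does not apply to them.

\begin{question}
Does Theorem \ref{MAIN} extend to higher degrees? Can a map with no invariant fibration have a Zariski dense neutral measure?
\end{question}

In \S\ref{S2} we state the results quoted from the literature. In \S\ref{S3} we specify the set of parameters and study the Green current. Neutral measures are excluded in \S\ref{S4}, and contraction is proved in \S\ref{S5}. In \S\ref{S6} we construct the two measures and finish the proof.

\section{Background}\label{S2}

\noindent{\bf Conventions.} We write $\omega=dd^c\log\|x\|$, scale distances so that $\CP^2$ has diameter $1/e$, and put $D_V=-\log\dist(\cdot,V)$. ``Current'' means closed positive $(1,1)$-current unless we say otherwise. We write $|S|=S\wedge\omega$ for its trace, $\nu(S,z)$ for its Lelong numbers, and $\|d\varphi\|_S^2=\int d\varphi\wedge d^c\varphi\wedge S$. Constants $C,c,\delta>0$ may change from line to line, and $\poly(n)$ stands for $C(n+1)^C$.

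We use the standard pluripotential theory in \cite{De}, including Siu's theorem, Demailly's regularization, and the closedness of $1_PS$ for a complete pluripolar set $P$. We also use \emph{locality} \cite[\S\S2--3]{Vu}: if a quasi-psh function $\varphi$ is $|S|$-integrable, then $dd^c\varphi\wedge S$ and $dd^c\max(\varphi,-N)\wedge S$ agree on $\{\varphi>-N\}$.

In the next three statements $f$ is a dominant rational map of $\CP^2$ with indeterminacy set $I$.

\begin{theo}[{\cite[Thm.~1]{dTV}}]\label{DTV}
Let $\mu_n=\frac1n\sum_{i<n}f^i_*(\omega\wedge f^{n*}\omega)/\deg f^n$. If $\mu_n\to\mu$ and $\int D_I\,d\mu_n\to\int D_I\,d\mu<\infty$, then $\mu$ is invariant and has entropy at least $\log\lambda_1$.
\end{theo}

\begin{lemm}[Pesin theory, see \cite{dT}]\label{PESIN}
Let $\mu$ be ergodic and adapted, with exponents $\chi_1\ge\chi_2$. If $\mu$ has positive entropy, then $\chi_1>0$. Let $\ve>0$ and $\chi^-=\max(0,-\chi_2)$. For almost every backward orbit and all large $n$, the corresponding branch of $f^{-n}$ is defined on the ball of radius $e^{-(\chi^-+\ve)n}$ about the initial point. All intermediate images have diameter at most $e^{-\ve n/2}$, and the derivative at the center has norm $e^{-\chi_2n+o(n)}$.
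\end{lemm}

\begin{theo}[\cite{LOP,Bu}, as combined in {\cite[\S\S3--4]{LZ}}]\label{CODING}
Let $\mu$ be ergodic and adapted, with no zero exponent. There are $\chi>0$, an irreducible countable Markov shift, and a continuous semiconjugacy from its regular part to the natural extension of $f$, such that $\mu$ lifts to a measure of the same entropy. The coding is injective on periodic points. A coded point of period $n$ has no multiplier of modulus in $[e^{-n\chi},e^{n\chi}]$, and it has as many expanding multipliers as $\mu$ has positive exponents.
\end{theo}

\section{Structure of $f_A$}\label{S3}

\subsection{A quadric}
Let $Q(x)=x_0^2-x_1x_2$, let $\cQ=\{x_3^2=Q(x)\}\subset\CP^3$, and let $\sigma$ change the sign of $x_3$. Put
\[
\pi(x,x_3)=A^{-1}x,\qquad \eta(x,x_3)=(x_0-x_3,x_1,x_2).
\]
Then $\pi:\cQ\to\CP^2$ is a double cover with deck involution $\sigma$. The map $\eta$ is the projection from $e=[1:0:0:1]$. It is birational, with inverse $h$, and $f=\pi\circ h$.

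The indeterminacy set $I$ consists of $p_1=[0:1:0]$ and $p_2=[0:0:1]$. The map $h$ blows them up to the two lines $E_1,E_2\subset\cQ$ through $e$. The critical set of $f$ consists of the line $E=\{x_0=0\}$ and the conic $R=\{Q=0\}$. The line is collapsed to $q=A^{-1}o$, where $o=[1:0:0]$, and the conic is mapped to the branch conic $B$. Note that $f_0$ preserves every line through $o$. Let
\[
\Sigma=B\cup\pi(E_1)\cup\pi(E_2)=\{P=0\},\qquad P(x)=(Qx_1x_2)(Ax),
\]
and let $D=C-\log(|P(x)|/\|x\|^4)\ge1$. Outside $\Sigma$, the map $f$ has two locally biholomorphic inverse branches.

Let $F$ be the quadratic lift of $f$, and put
\[
\ell=\log\frac{\|F\|}{\|x\|^2}=-D_I+O(1),\qquad \tilde F=\frac{F}{2x_0},\qquad b=\log\frac{\|\tilde F\|}{\|x\|}.
\]
Viewed on $\cQ$, the function $b$ is $-\log\dist(\cdot,e)+O(1)$. Backward orbits of $f$ lift to backward orbits of $\tilde F$ in $\C^3$:
\begin{equation}\label{BACK}
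z_{j+1}=\eta\bigl(Az_j,\pm\sqrt{Q(Az_j)}\bigr),\qquad \|z_n\|\le(C\|A\|)^n\|z_0\|.
\end{equation}
Let $\Lambda\varphi$ be the average of $\varphi$ over the two preimages. The same average over the two lifts \eqref{BACK} acts on psh potentials $g=\log\|x\|+w$. It defines a continuous operator $\Lambda=\frac12\pi_*\eta^*$ on currents of mass one. Finally, put
\[
I_n=f^{-n}(I),\qquad U_n=\sum_{j\le n}\Lambda^jD+\Lambda^{n+1}(b^2).
\]

\subsection{Typical parameters}
Call $A$ \emph{typical} if it satisfies the following conditions.
\begin{enumerate}
\item[(T1)] Every $I_n$ is disjoint from $\Sigma$, and $U_n(p)\le\poly(n)$ for $p\in I$.
\item[(T2)] $\int_RU_n\,\omega+\int_R\Lambda^{n+1}(db\wedge d^cb)\le\poly(n)$.
\item[(T3)] The orbit of $q$ avoids $E$, and $A$ preserves no line through $o$.
\item[(T4)] Backward orbits of periodic points avoid $\Sigma$. No multiplier has modulus one. The function $b$ has different averages on different cycles.
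\end{enumerate}
Since $q\in\Sigma$, condition (T1) gives $\deg f^n=2^n$. It also shows that the closure of the graph of $f^n$ meets the diagonal only at points whose orbits avoid $I$. A curve of such points would meet $E$, contrary to (T3). So $f^n$ has $1+2^n+2^n$ fixed points, counted with multiplicity. They are simple by (T4).

\begin{prop}\label{TYPICAL}
Almost every $A$ is typical.
\end{prop}

\begin{proof}
The first part of (T3) is a countable list of algebraic inequalities that hold for $A={\rm Id}$. The second part clearly holds generically.

Call a rank one matrix $A_0=a\otimes\xi$ \emph{admissible} if $Q(a)a_1a_2\ne0$ and the linear form $\xi$ vanishes neither on $I$ nor at $a_\pm=\eta(a,\pm\sqrt{Q(a)})$. Let $A$ be close to $A_0$. If $\|A_0z\|\ge C\|A-A_0\|\,\|z\|$, then the preimages of $z$ lie in small balls about $a_\pm$. The inverse branches strongly contract these balls, and $D$ and $b$ are bounded on them. We say that such backward orbits are \emph{trapped}.

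\smallskip\noindent\emph{First moments.}
We treat (T1) and (T2) together, on the parameter space $\mathcal X=\CP^8\times\CP^k$ with $k=0$ or $1$. For $k=0$ the initial point is $z_0=p_1$, and $p_2$ is symmetric. For $k=1$ it is $z_0=(t_0t_1,t_0^2,t_1^2)\in R$. Normalize $\|A\|=\|t\|=1$.

The product $N_n$ of $P(z_n)$ over the $2^n$ branches is a polynomial in $(A,t)$ of degree $O(n2^n)$. We have $\log|N_n|\le Cn2^n$ everywhere, and $\log|N_n|\ge-Cn2^n$ on a fixed open set of trapped parameters. Hence $\log|N_n|$ has $L^1$ norm $O(n2^n)$, and so $\int_{\mathcal X}\Lambda^nD(z_0)=O(n)$.

\smallskip\noindent\emph{No branch $z_n$ vanishes along a hypersurface.}
Suppose that $k=0$ and that $\Delta$ is the equation, of degree $m>0$, of the union of such hypersurfaces. It is a semi-invariant for conjugation by ${\rm diag}(1,\alpha,\alpha^{-1})$. On the subspace $\{Ap_1=a'p_1\}$ we have $z_n=a'^np_1$. There $\Delta$ is a nonzero multiple of $a'^m$, so it has weight zero. On $\{Ap_1=b'p_2,\ Ap_2=c'p_2\}$ we have $z_n=b'c'^{n-1}p_2$. There $\Delta$ is a nonzero monomial in $b',c'$ of weight zero, hence a multiple of $c'^m$. These two formulas disagree on the intersection of the subspaces. For $k=1$, restricting to $z_0=p_1$ shows that the hypersurface is $\CP^8\times\{t\}$, and this is excluded by trapping.

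\smallskip\noindent\emph{Second moments.}
Put $\beta=Cn-\log\|z_n\|\ge0$ and $d=\dim\mathcal X$. The coordinates of $z_n$ are integral over $\mathbb Z[A,t]$ and have bidegree $(n,2k)$. Normalize the integral model of $\mathcal X$ in the algebra of degree $2^n$ generated by the branches, and blow up the ideal of these coordinates.

On this model consider three Hermitian line bundles with Fubini--Study metrics: $\bar H=O(1,1)$, $\bar L=z_n^*O(1)$, and $\bar M=O(n,2k)$ with its metric multiplied by $e^{-Cn}$. They are semipositive and generated by sections of norm at most one. Their products therefore have nonnegative arithmetic degree on effective cycles \cite{BGS}. The difference $\bar M-\bar L$ is effective, with Green function $\beta$. Hence
\[
\int\beta\,c_1(\bar L)\,c_1(\bar H)^{d-1}\le(\bar M-\bar L)\bar L\bar H^{d-1}\le\bar M^2\bar H^{d-1}\le Cn^22^n .
\]
By the previous step $\beta$ is finite over a general curve in $\mathcal X$, and there $dd^c\beta=c_1(\bar M)-c_1(\bar L)$. Integrating by parts on such curves gives
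\[
\int_{\mathcal X}\sum_{\rm branches}|\nabla\beta|^2\le Cn^22^n .
\]
The function $V=(\sum\beta^2)^{1/2}$ satisfies $|\nabla V|^2\le\sum|\nabla\beta|^2$, and it is $O(n2^{n/2})$ on the trapped open set. By Poincar\'e's inequality, $\int V^2\le Cn^22^n$. Since $b(z_n)=\log\|z_{n-1}\|-\log\|z_n\|$, the Borel--Cantelli lemma now gives (T1) and (T2) for almost every $A$.

\smallskip\noindent\emph{Cycles.}
Let $\mathcal Z$ be a component of the variety of points of period $n$, of degree $m\ge1$ over the space of matrices. Going backward around the cycle multiplies a lift by a scalar $\theta$, and the average of $b$ is $-\frac1n\log|\theta|$. By \eqref{BACK}, the product of $\theta$ over the sheets of $\mathcal Z$ is a nonzero homogeneous polynomial in $A$ of degree $nm$.

Near an admissible $A_0$, either a cycle is trapped and $|\theta|^{1/n}$ is bounded below, or $|\theta|^{1/n}\le C\|A-A_0\|$. A nonzero form of degree $nm$ cannot vanish to order $nm$ at all admissible $A_0$, because these span the space of matrices. So $\mathcal Z$ has a trapped sheet near some $A_0$. On that sheet the multipliers are large and the backward orbits avoid $\Sigma$. This gives the first two assertions of (T4) for almost every $A$.

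For the last assertion, suppose that $\theta^{n'}/\theta'^n$ is constant on a dominant component of the variety of pairs of cycles, of periods $n$ and $n'$. We must show that the two cycles coincide. Pass to a sheet on which the first is trapped. By the alternative above, the second is trapped too.

Restrict to matrices preserving the line through $o$ and $a$. This line contains the trapped cycles. It has coordinates in which $\tilde F=M(u^2,v^2)/(u+v)$ with $M$ linear. If the lifts $(u_j,v_j)$ are permuted by $M(u^2,v^2)$, then $\theta=\prod(u_j+v_j)$. Replace $M$ by $GMG^{-2}$, where $G={\rm diag}(\alpha,1)$ and $\alpha$ is near $1$. Then $\theta$ becomes $\prod(\alpha u_j+v_j)$, and the roots of this polynomial in $\alpha$ determine the cycle. So the two cycles coincide.
\end{proof}

From now on $A$ is a fixed typical matrix.

\subsection{Backward orbits}
An inverse branch at $z\notin\Sigma$ is defined on a ball of radius $e^{-CD(z)}$ and has derivative at most $e^{CD(z)}$ there. Its value $z_1$ satisfies $D_I(z_1)\le CD(z)$. Composing these estimates and applying Markov's inequality gives the following.

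\begin{lemm}\label{GOOD}
For all $z$, $n$ and $M\ge1$, all but a proportion $CU_n(z)/M$ of the branches of $f^{-n}$ at $z$ are \emph{good} in this sense. The branch and its intermediate steps extend to $e^{M/4}$-Lipschitz maps on $B(z,2e^{-M})$, and $D_I<M$ on all their images after the initial ball.
\end{lemm}

We regard the backward orbit $(z_j)$ as a Markov chain in which each preimage has probability $1/2$. Applying the lemma at the points of $I$ gives
\begin{equation}\label{RETURN}
D_I(z_0)\ge M\ \Longrightarrow\ \mathbb P\bigl(D_I(z_j)\ge M\text{ for some }1\le j\le n\bigr)\le\poly(n)/M .
\end{equation}

\begin{lemm}\label{LOJ}
We have $D_I\circ f^n\le C2^{4n/5}D_{I_n}$.
\end{lemm}

\begin{proof}
Take $M=2^{n/2}$ and a general point $x$. We may assume that $y=f^n(x)$ lies in $B(p,e^{-M})$ for some $p\in I$. If $x$ lies on a good branch at $p$, then $D_I(y)\le D_{I_n}(x)+M$.

Otherwise, let $k\le\poly(n)2^{n/2}$ be the number of remaining branches. For a unit linear form $\xi$ vanishing at $x$, the product of $\xi(z_n)$ over these branches is holomorphic on the ball. It is bounded by $C^{nk}$ and vanishes at $y$. So its value at $p$ is at most $C^{nk}e^M\dist(y,p)$. Take logarithms and average over $\xi$ to get
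\[
D_I(y)\le kD_{I_n}(x)+Cnk+M+\sum\bigl|\log\|z_n\|\bigr| ,
\]
where the sum runs over the remaining branches at $p$. By (T1) and Cauchy--Schwarz, this sum is at most $\poly(n)(k2^n)^{1/2}$.
\end{proof}

\subsection{The Green current}
Put $\gamma_n=\sum_{i<n}2^{-i-1}\ell\circ f^i$ and $\gamma=\lim\gamma_n$. Then
\[
T_n=\omega+dd^c\gamma_n=2^{-n}f^{n*}\omega,\qquad T=\omega+dd^c\gamma,\qquad \gamma\circ f^n=2^n(\gamma-\gamma_n),
\]
and $f^*T=2T$.

\begin{lemm}\label{GREEN}
\begin{enumerate}
\item If a positive measure $m$ gives mass at most $r^{1/2}$ to every ball of radius $r$, then $\int|\gamma-\gamma_n|\,dm\le C2^{-\delta n}$. If the bound is only $\min(1,(Lr)^{1/2})$ with $L\ge1$, then $\int|\gamma|\,dm\le C(1+\log L)$.
\item Let $\Psi$ be a holomorphic embedding of a bidisk $\Delta\subset\C^2$ into a fixed chart, with $L$-Lipschitz inverse, $L\ge1$. For $\Delta'\Subset\Delta$ and $\varphi$ psh on $\Delta$, we have $\int_{\Delta'}|\varphi|\,d|\Psi^*T|\le C(1+\log L)\|\varphi\|_{L^1(\Delta)}$.
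\item Let $S=\omega+dd^cw$ with $w\le0$ be a smooth current, or $[B]/2$. Then
\[
2^{-n}\|d(\ell\circ f^n)\|_S^2\le C\int\dist(\cdot,I)^{-2}\,d|\Lambda^nS|\le\poly(n)+C\sum_{p\in I}|\Lambda^nw(p)| .
\]
\item A current $T'\le T$ of mass $t$ has $\nu(T',z)=2^{-n-1}t$ for all $z\in I_n$.
\end{enumerate}
\end{lemm}

\begin{proof}
Since $I_n$ has $2^{n+1}$ points, we have $\int D_{I_n}dm\le C(n+1+\log L)$. So (1) follows from Lemma \ref{LOJ}. It applies to the trace of every current, and in particular $T$ charges no curve.

For (2), we may assume $\varphi\le0$. Insert a cutoff and move $dd^c$ from the potential of $\Psi^*T$ to the other factor. The term containing $dd^c\varphi$ is bounded by (1). The other terms are bounded by H\"older's inequality, since $\varphi$ and $\nabla\varphi$ lie in $L^{5/4}_{\rm loc}$.

The first inequality of (3) follows from $d\ell\wedge d^c\ell\le C\dist(\cdot,I)^{-2}\omega$. For the second, apply Jensen's formula at $p$ to the potential of $\Lambda^nS$. This potential is at most $Cn$, and at $p$ it is at least $\Lambda^nw(p)-\poly(n)$.

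For (4), note that $\nu(T_m,z)=2^{-n-1}$ when $z\in I_n$ and $m>n$. The squares of these numbers add up to $1$ over $\bigcup I_n$. B\'ezout's inequality with $T_m$ gives
\begin{equation}\label{BEZOUT}
\sum_n2^{-n-1}\sum_{z\in I_n}\nu(S,z)\le\|S\|
\end{equation}
for every current $S$. Equality holds for $T$, hence for $T'$ and $T-T'$. Since $T'$ charges no curve, Demailly's regularization gives $\sum\nu(T',z)^2\le t^2$. The claim is the equality case of Cauchy--Schwarz.
\end{proof}

By (1), $\gamma$ can be approximated by continuous functions uniformly in $L^1(m)$ over all the measures $m$ considered there. So $S\wedge T$ is defined for every current $S$ and depends continuously on $S$. Also $\gamma(q)>-\infty$, because $\gamma$ is integrable on $E$.

The same remarks apply on $\cQ$ to $T_\cQ=\frac12\pi^*T=\omega_\cQ+dd^c\gamma_\cQ$. Here $\omega_\cQ$ is a $\sigma$-invariant K\"ahler form and $\gamma_\cQ-\frac12\gamma\circ\pi$ is smooth. For a current $S$ of mass one on $\CP^2$, define the probability measure
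\[
\hat\mu_S=\eta^*S\wedge T_\cQ .
\]

\begin{lemm}\label{HAT}
We have $\int b\,d\hat\mu_S\le C$, $\ \eta_*\hat\mu_S=S\wedge T$ and $\pi_*\hat\mu_S=\Lambda S\wedge T$.
\end{lemm}

\begin{proof}
Let $v=\log(\|\eta y\|/\|y\|)=-b+O(1)$. Replace $T$ by $T_m$, which is smooth near $q$, and integrate by parts in $\int v\,\eta^*S\wedge\pi^*T_m$. Up to a multiple of the trace of $\eta^*S$, the measure $dd^cv\wedge\eta^*S$ is the image of $|S|$ plus an atom at $e$. So the integral is bounded uniformly in $m$, by Lemma \ref{GREEN}(1) and $\gamma(q)>-\infty$. Upper semicontinuity of $v$ gives the first claim. In particular $\hat\mu_S(\{e\})=0$, so the other two claims follow by continuity from the case of smooth $S$.
\end{proof}

\section{Proof of non-existence of neutral measures}\label{S4}

Let $\mathcal S$ be the set of currents of mass one with $\Lambda S=S$. It is compact and convex.

\begin{prop}\label{NEUTRAL}
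There is no $S\in\mathcal S$ for which $\hat\mu_S$ is $\sigma$-invariant.
\end{prop}

\begin{lemm}\label{LELONG}
If a current $S$ satisfies $\Lambda S=S$ outside $\Sigma$, then $\nu(S,\cdot)=0$ on $I$. If $S\in\mathcal S$, then $S$ charges no curve, and $\nu(S,z)=0$ whenever the backward orbits of $z$ avoid $\Sigma$.
\end{lemm}

\begin{proof}
At such a point, $\nu(S,z)$ is the average of $\nu(S,\cdot)$ over the $2^n$ distinct points of $f^{-n}(z)$. So all the terms of the outer sum in \eqref{BEZOUT} are equal, and they must vanish.

Let $S\in\mathcal S$ charge a curve. Let $\Gamma$, of degree $d$, be the union of the curves having the largest coefficient in $S$. The coefficient of a curve is at most the average of those of its preimages, since $\nu(S,\cdot)=0$ on $I$. Hence the strict preimage of $\Gamma$ is reduced and contained in $\Gamma$. Its degree is $2d-{\rm mult}_q\Gamma$. So $\Gamma$ is a union of lines through $q$, and it equals its preimage, which is a union of lines through $o$. This contradicts (T3).

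By Siu's theorem, only finitely many points now have Lelong number above any given $\ve>0$. The averaging formula gives the last claim.
\end{proof}

For the rest of this section, suppose that $S\in\mathcal S$ and that $\hat\mu_S$ is $\sigma$-invariant. Write $g=\log\|x\|+w$, with $w\le0$, for a potential of $S$. Then $\Lambda g=g-c_*$ for a constant $c_*$. On $\cQ$ put
\[
\hat S=\eta^*S,\quad \hat S'=\sigma^*\hat S,\quad a=g\circ\eta-\log\|y\|-C\le-1,\quad a'=a\circ\sigma,\quad u=a-a'.
\]
Our hypothesis says that $dd^cu\wedge T_\cQ=0$. The next lemma is a Liouville theorem. Some care is needed, because $u$ need not have finite energy.

\begin{lemm}\label{CLOSED}
If $\phi$ is smooth and bounded, with bounded derivative, then $\phi(u)T_\cQ$ is closed.
\end{lemm}

\begin{proof}
\emph{Step 1.} By Lemma \ref{HAT}, $\mu=S\wedge T$ is stationary for the backward chain. Take $n$ of the order of $M^\delta$, so that the right side of \eqref{RETURN} is at most $1/2$. The events ``$j$ is the last time in $[0,n]$ with $D_I(z_j)\ge M$'' are disjoint, and each has probability at least $\frac12\mu(D_I\ge M)$. So $\mu(D_I\ge M)\le CM^{-\delta}$. By Borel--Cantelli, $\gamma>-\infty$ almost everywhere for $\mu$.

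Let $\Theta$ be a current with $\Theta\le\hat S+\hat S'$, and let $\gamma^N=\max(\gamma_\cQ,-N)$. By locality and equality of masses, $\Theta\wedge(\omega_\cQ+dd^c\gamma^N)$ converges to $\Theta\wedge T_\cQ$ in total variation. Also $\|d\gamma^N\|_\Theta<\infty$. Integrating by parts, we conclude that for smooth functions with $|\psi|\le1$,
\begin{equation}\label{SMALL}
\int\psi\,\Theta\wedge(T_\cQ-\omega_\cQ)\to0\qquad\text{as }\|d\psi\|_\Theta\to0 .
\end{equation}

\emph{Step 2.} We show that $\hat S$ and $\hat S'$ agree on $Z=\{a+a'=-\infty\}$. Regularize $a$ and $a'$ at scale $r$ by averaging over automorphisms of $\cQ\cong\CP^1\times\CP^1$. Put $v_r=a_r+a'_r$ and $\theta_r=a_r/v_r$.

In any chart, Jensen's formula gives $a_r(y)=-c\int_r^1|\hat S|(B(y,t))\,t^{-3}dt+O(1)$, and likewise for $a'_r$. By Besicovitch's differentiation theorem, $\theta_r$ converges almost everywhere on $Z$ to the density $\theta$ of $|\hat S|$ with respect to $|\hat S+\hat S'|$. This holds for every constant Hermitian metric in the chart, so $\hat S=\theta(\hat S+\hat S')$ on $Z$.

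Let $\tau$ be a smooth cutoff equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Integration by parts bounds $\int|a_r|^{-3/2}da_r\wedge d^ca_r\wedge\Theta$ uniformly in $r$, and likewise for $a_r'$. Hence both $\psi=\tau(v_r/N)$ and $\psi=\theta_r\tau(v_r/N)$ satisfy $\|d\psi\|_\Theta^2\le CN^{-1/2}$. Apply \eqref{SMALL} to $\hat S$ and $\hat S'$, let $r\to0$, and then let $N\to\infty$. Since $\hat S\wedge T_\cQ=\hat S'\wedge T_\cQ$, we obtain
\[
\int_Z(\hat S-\hat S')\wedge\omega_\cQ=\int_Z\theta\,(\hat S-\hat S')\wedge\omega_\cQ=0 .
\]
Thus $(2\theta-1)^2$ has zero integral over $Z$, and $1_Z\hat S=1_Z\hat S'$.

\emph{Step 3.} Subtract this common closed part. We get cohomologous currents $\Theta_1,\Theta_2$, with potentials $a_1,a_2\le0$, such that $a_1-a_2=u$ and $\Theta_1\wedge T_\cQ=\Theta_2\wedge T_\cQ$. By \eqref{SMALL} with $\psi=\tau(v_r/N)$, this measure does not charge $Z$, and $Z$ contains the poles of the $a_i$. Locality then gives
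\begin{equation}\label{FLUX}
\|d\max(a_i,-M)\|_{T_\cQ}^2=o(M).
\end{equation}

Put $\tau_M=1-\tau((a_1+a_2)/M)$, and integrate $\tau_M\arctan u$ against the zero measure $(\Theta_1-\Theta_2)\wedge T_\cQ$. By locality we may truncate the $a_i$ at $-3M$ and integrate by parts. This yields
\[
\int\frac{\tau_M}{1+u^2}\,du\wedge d^cu\wedge T_\cQ\le\frac CM\sum_i\|d\max(a_i,-3M)\|_{T_\cQ}^2\longrightarrow0 .
\]
So $du\wedge d^cu\wedge T_\cQ=0$ wherever $a_1+a_2>-\infty$. The mass of $d(\tau_M\phi(u)T_\cQ)$ is therefore at most $C\|d\tau_M\|_{T_\cQ}$, which tends to zero by \eqref{FLUX}.
\end{proof}

\begin{lemm}\label{COB}
We have $w\circ f-w=c_*-b$ almost everywhere for $|T|$.
\end{lemm}

\begin{proof}
Since $\Lambda g=g-c_*$, it suffices to prove that $u=0$ almost everywhere for $|T_\cQ|$. Suppose not. As $u$ is odd under $\sigma$, Lemma \ref{CLOSED} gives nonzero currents $T_\pm\le T$ carried by $\{\pm u\circ h\ge\ve\}$ for some $\ve>0$. Fix $z\in I_1$. By Lemma \ref{GREEN}(4), both currents have positive Lelong number at $z$.

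Apply Lemma \ref{GREEN}(3) to a smooth current with potential $\frac12\log(\dist(\cdot,z)^2+r^2)+O(1)$, chosen to dominate $cr^{-2}\omega$ on $B(z,r)$. A point of $I_n$ with $n\ge2$ can be close to $z$ only if its second image is close to $\Sigma$. So (T1) bounds the right side by $\poly(n)$, uniformly in $r$, for $n\ne1$. The term $\ell\circ f$ has a simple logarithmic pole at $z$ and is estimated directly. Summing over $n$, we find that the gradients of the rescaled functions $\gamma(z+r\,\cdot)$ are locally bounded in $L^2$.

By Lemma \ref{LELONG}, $\nu(S,z)=0$. So there are constants $c_r$ such that $w(z+r\,\cdot)-c_r\to0$ in $L^1_{\rm loc}$, and the truncations of these functions at $-1$ tend to zero in $W^{1,2}_{\rm loc}$. Integrating by parts, we see that $w-c_r\to0$ in measure for $r^{-2}|T|$ on $B(z,r)$.

The same holds at the other preimage of $f(z)$. Hence $u\circ h$, minus a constant depending on $r$, tends to zero in this measure. But $T_+$ and $T_-$ each carry a definite part of it, which is a contradiction.
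\end{proof}

To use this identity at a periodic point, we must know that $T$ is present there. Let $x$ have period $k$, and let $\lambda$ be its multiplier of largest modulus. If $|\lambda|>1$, there is an entire curve $\zeta$ with $\zeta(0)=x$, $\zeta'(0)\ne0$ and $f^k\zeta(t)=\zeta(\lambda t)$.

\begin{lemm}\label{SUPPORT}
The measure $\zeta^*T$ charges every neighborhood of $0$.
\end{lemm}

\begin{proof}
Suppose not. Then $\zeta$ has a holomorphic lift to $\C^3\setminus\{0\}$ on which $\log\|x\|+\gamma$ vanishes, and it avoids every $I_n$. Let $t_j$ be the Nevanlinna characteristic of $f^j\zeta$ on a small fixed circle. Let $m_j$ be the mean of $D_I\circ f^j\zeta$ on that circle. Then $t_j\to\infty$, and Lemma \ref{GREEN}(1) gives $t_j\le C2^{(1-\delta)j}$. Moreover
\[
t_{j+1}=2t_j-m_j+O(1),\qquad m_j\le t_j+O(1),
\]
the inequality being the first main theorem for the line $E\supset I$.

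By (T1), $D_I\circ f^i=D_{I_i}+O_i(1)$. The number $t_j$ is the characteristic, at a large radius, of one of the $k$ finite order curves $\zeta,\dots,f^{k-1}\zeta$. Project from a general point and apply the second main theorem to the image of $I_0\cup\dots\cup I_{K-1}$. For fixed $K$ and large $j$ this gives $\sum_{i<K}m_{j+i}\le3t_j$. So at most $3/\ve$ of these terms exceed $\ve t_j$, and $t_{j+K}\ge(2-2\ve)^{K-3/\ve}t_j$. For small $\ve$ and large $K$ this contradicts the upper bound on $t_j$.
\end{proof}

\begin{lemm}\label{AVERAGE}
The average of $b$ on every repelling or saddle cycle is $c_*$.
\end{lemm}

\begin{proof}
Let $x$ have period $k$, and put $\beta=\sum_{j<k}(b(f^jx)-c_*)$. By Lemma \ref{COB}, for $|T|$-almost every $z$ whose first $n$ iterates under $f^k$ stay near $x$,
\begin{equation}\label{DRIFT}
w(f^{kn}z)-w(z)=-n\beta+O(1).
\end{equation}
By (T4) and Lemma \ref{LELONG}, $\nu(S,x)=0$.

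If $x$ is repelling, it follows that $\frac1nw\circ f^{-kn}\to0$ in $L^1$ near $x$. By Lemma \ref{GREEN}(2), this also holds in $L^1(|T|)$. Since $x\in{\rm supp}\,T$ by Lemma \ref{SUPPORT}, equation \eqref{DRIFT} gives $\beta=0$.

If $x$ is a saddle with multipliers $\lambda',\lambda$, take its local invariant manifolds as coordinate axes. On a small bidisk put $\Phi_n(s,t)=(\lambda'^ns,\lambda^{-n}t)$ and $\Psi_n=f^{kn}\Phi_n$. The image of $\Phi_n$ stays near $x$ for $n$ forward and $n$ local backward iterates of $f^k$. Use \eqref{DRIFT} in whichever direction is appropriate, together with $w\le0$, to get
\[
w\circ\Phi_n\le-n|\beta|+C\qquad\text{almost everywhere for }|\Psi_n^*T| .
\]

The supremum of a psh function over a polydisk is a convex function of the logarithms of the radii. As $\nu(S,x)=0$, it follows that $w\circ\Phi_n-c_n\to0$ in $L^1_{\rm loc}$ for constants $c_n=o(n)$. The inverse of $\Psi_n$ is $e^{Cn}$-Lipschitz. So Lemma \ref{GREEN}(2) shows that the integral of $|w\circ\Phi_n-c_n|$ against $|\Psi_n^*T|$ over a smaller bidisk is $o(n)$.

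On the other hand, $\Psi_n(s,t)\to\zeta(t)$. The images of Lebesgue measure under $\Psi_n$ satisfy the hypothesis of Lemma \ref{GREEN}(1) up to a uniform constant. Hence $\Psi_n^*T\to\zeta^*T$, and the masses are bounded below by Lemma \ref{SUPPORT}. Thus $\beta=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{NEUTRAL}]
By Lemma \ref{AVERAGE} and (T4), all cycles except at most one are attracting. Let $\alpha_1,\alpha_2$ be the multipliers at a fixed point of $f^n$. The holomorphic Lefschetz formula for the graph of $f^n$ and for its transpose gives
\[
\sum\frac1{(1-\alpha_1)(1-\alpha_2)}=1,\qquad\sum\frac{\alpha_1\alpha_2}{(1-\alpha_1)(1-\alpha_2)}=2^n .
\]
Indeed, the class of the diagonal in $H^2(\CP^2\times\CP^2,{\rm pr}_i^*K)$ is ${\rm pr}_i^*[\omega^2]$, and these sums are its residues on a desingularization of the graph. Subtracting them and taking real parts, we get
\[
\frac12\sum\Bigl(\frac{1-|\alpha_1|^2}{|1-\alpha_1|^2}+\frac{1-|\alpha_2|^2}{|1-\alpha_2|^2}\Bigr)=1-2^n .
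\]
Attracting points contribute positive terms, and one hyperbolic cycle contributes a bounded amount. This is impossible for large $n$.
\end{proof}

\section{Proof of exponential contraction}\label{S5}

The map $S\mapsto\hat\mu_S$ is continuous and affine. By Proposition \ref{NEUTRAL} and the Hahn--Banach theorem, there is a smooth function $\kappa$ on $\cQ$ with
\begin{equation}\label{KAPPA}
\kappa\circ\sigma=-\kappa,\qquad\int\kappa\,d\hat\mu_S\le-1\quad\text{for all }S\in\mathcal S.
\end{equation}
For $s>0$ put $y_j=h\circ f^j$ and $W_n=\exp(s\sum_{j<n}\kappa\circ y_j)$. Since $\kappa$ takes opposite values at the two preimages of a point,
\begin{equation}\label{AZUMA}
\Lambda^n(W_n^{\pm1})\le e^{Cs^2n}.
\end{equation}

\begin{prop}\label{DECAY}
For every small $s>0$ and all smooth currents $S$ and $S'=\omega+dd^c\varphi'$ of mass one,
\[
\int W_n\,S\wedge T\le2e^{-sn/2},\qquad 2^{-n}\int W_n\,S\wedge f^{n*}S'\le C(1+\|\varphi'\|_\infty)e^{-sn/2}.
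\]
The constant does not depend on $S$ or $S'$.
\end{prop}

\begin{proof}
We compute on a resolution of the iterates, where the $W_j$ are smooth. Put $\alpha_j=f^{j*}\omega$ and
\[
P_j=\int W_j\,S\wedge T,\qquad N_j=2^{-j}\int W_j\,S\wedge\alpha_j,\qquad\bar N_j=\max_{l\le j}e^{-s(j-l)}N_l .
\]
Consider the positive, non-closed currents $Z_j=2^{-j}f^j_*(W_jS)$ on $\CP^2$ and $\hat Z_j=2^{-j}y_{j*}(W_jS)$ on $\cQ$.

\emph{These currents are almost closed.} We have $y_l^*\omega_\cQ\le C(\alpha_l+\alpha_{l+1})$. With $\Omega_j=\sum_{l\le j}(j-l+1)^2\alpha_l$, this gives
\[
dW_j\wedge d^cW_j\le Cs^2W_j^2\Omega_j,\qquad\pm dd^cW_j\le CsW_j\Omega_j .
\]
Since $W_j\le e^{Cs(j-l)}W_l$, for small $s$ we also have
\begin{equation}\label{OMEGA}
2^{-j}\int W_j\,S\wedge\Omega_j\le C\bar N_j .
\end{equation}

Test $dd^cZ_j$ against a smooth bounded function of the form $(\dist(\cdot,z)^2+r^2)^{1/2}$. This shows that $|Z_j|$ gives mass at most $Cr\bar N_j$ to balls of radius $r$. We may therefore apply Lemma \ref{GREEN}(1) to $|Z_l|$. Using $\gamma\circ f^j=2^{j-l}(\gamma-\gamma_{j-l})\circ f^l$, we obtain
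\[
2^{-j}\int|\gamma\circ f^j|\,W_j\,S\wedge\alpha_l\le Ce^{Cs(j-l)}2^{-\delta(j-l)}\bar N_j .
\]
So \eqref{OMEGA} remains true with the extra factor $|\gamma\circ f^j|$.

Now write $T=2^{-j}f^{j*}T$ and integrate by parts. This gives
\begin{equation}\label{PN}
P_j=N_j+O(s)\bar N_j .
\end{equation}
As $P_{j+1}=(1+O(s))P_j$, it follows that $\bar N_{j+1}=(1+O(s))\bar N_j$. The same arguments on $\cQ$ give the same bound on balls for $\hat Z_j$. They also show that $d\hat Z_j$ is $O(s)\bar N_j$ and that
\begin{equation}\label{STEP}
P_{j+1}-P_j=s\int(\kappa\,\omega_\cQ+\gamma_\cQ\,dd^c\kappa)\wedge\hat Z_j+O(s^2)\bar N_j .
\end{equation}

\emph{The weighted mass decreases.} Put $K=\lfloor s^{-1/2}\rfloor$. We claim that for small $s$, uniformly in $S$ and $j$,
\begin{equation}\label{DROP}
P_{j+K}\le P_j-sK\bigl(P_j-\tfrac1{10}\bar N_j\bigr).
\end{equation}
Suppose that this fails along a sequence with $s\to0$. Average $Z_l/\bar N_j$ and $\hat Z_l/\bar N_j$ over $j\le l<j+K$, and pass to limits $Z$ and $\hat Z$. These are closed, and $Z$ has mass $t=\lim P_j/\bar N_j$.

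From $2Z_{l+1}=\pi_*(e^{s\kappa}\hat Z_l)$ we get $\pi_*\hat Z=2Z$. Also $\hat Z=\eta^*Z$ outside $E_1\cup E_2$. Hence $\Lambda Z=Z$ outside $\Sigma$, and Lemma \ref{LELONG} shows that $\eta^*Z$ does not charge $E_1$ or $E_2$. So $\hat Z\ge\eta^*Z$. Their images under $\pi$ have the same mass, so the two currents are equal. Thus $Z\in t\mathcal S$.

By the bound on balls and Lemma \ref{GREEN}(1), we may pass to the limit in the average of \eqref{STEP}. With \eqref{KAPPA}, this gives $\lim(P_{j+K}-P_j)/(sK\bar N_j)\le-t$, contradicting the failure of \eqref{DROP}.

The bound $P_j\le2e^{-sj/2}$ is clear for $j<K$. It follows for all $j$ by induction from \eqref{PN} and \eqref{DROP}, and then $\bar N_j\le3e^{-sj/2}$. One more integration by parts, using \eqref{OMEGA}, replaces $\omega$ by $S'$.
\end{proof}

Fix $s$ so small that the right side of \eqref{AZUMA} is at most $e^{sn/4}$, and put $\rho=e^{-s/8}$. Let $\beta_{z,r}$ be the smooth current whose potential is a regularized maximum of $\log r$ and $\log(\|x\wedge z\|/\|x\|\|z\|)$. Then $\beta_{z,r}^2$ is a radial probability measure supported at distance comparable to $r$ from $z$. Rescaling $r$ by a constant, we take its support to lie in $B(z,r)$.

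\begin{lemm}\label{CONTRACT}
Let $z\in\CP^2$ and $0<r<1/e$.
\begin{enumerate}
\item The mean over $B(z,r)$ of $2^{-n}\sum_{\rm branches}\|Df^{-n}\|$ is at most $C\rho^nr^{-1}|\log r|$.
\item If $\varphi$ is $\omega$-psh and $-M\le\varphi\le0$, then $\|\Lambda^n\varphi-\int\Lambda^n\varphi\,\omega^2\|_{L^1}\le C\sqrt M\rho^n$. If $\varphi$ is also continuous, then
\[
\Bigl|\int\Lambda^n\varphi\,(\beta_{z,r}^2-\omega^2)\Bigr|\le C\sqrt M\,\rho^n|\log r| .
\]
\end{enumerate}
\end{lemm}

\begin{proof}
In each case apply Cauchy--Schwarz with the weights $W_n$ and $W_n^{-1}$, and then use Proposition \ref{DECAY} and \eqref{AZUMA}. For (1), take $S=\omega$ and a current $S'$ that dominates $cr^{-2}\omega$ on the ball and has potential $O(|\log r|)$.

For (2), we may assume that $\varphi$ is smooth. Then $d\varphi\wedge d^c\varphi$ is at most the current $\frac12dd^c(\varphi+M)^2+M\omega$, which has mass $M$. Taking $S'=\omega$ bounds $\nabla\Lambda^n\varphi$ in $L^1$, and the first inequality follows from Poincar\'e's. For the second, write $\beta_{z,r}^2-\omega^2=dd^c\varphi'\wedge(\beta_{z,r}+\omega)$ and integrate by parts. Here $\|\varphi'\|_\infty$ and $\|d\varphi'\|^2_{\beta_{z,r}+\omega}$ are both $O(|\log r|)$.
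\end{proof}

\section{Proof of Theorem \ref{MAIN}}\label{S6}

In this section $\rho<1$ may increase from line to line.

\subsection{The repelling measure}
Let $\nu_n=2^{-n}f^{n*}\omega^2$. This is the law of $z_n$ when $z_0$ has law $\omega^2$. Let $\varphi$ be $\omega$-psh with $\sup\varphi=0$. We claim that
\begin{equation}\label{TAIL}
\nu_n(\varphi<-M)\le\poly(n)/M^2 .
\end{equation}

Put $d_j=D_I(z_j)$. The density of $\nu_j$ at $z_j$ is at most $\exp(C\sum_{l\le j}d_l)$, and $d_j\le CD(z_{j-1})$ for $j\ge1$. By exponential integrability of quasi-psh functions, each of the events
\[
\Bigl\{\varphi(z_n)<-t,\ \sum_{l\le n}d_l\le ct\Bigr\},\qquad\Bigl\{d_j>t,\ \sum_{l<j}d_l\le ct\Bigr\}
\]
has probability at most $Ce^{-ct}$. Put $M'=cM/(n+1)^3$. Outside an event of probability $C(n+1)e^{-cM'}$, the inequality $\varphi(z_n)<-M$ therefore forces $d_j\ge M'$ at three different times. Applying \eqref{RETURN} twice proves \eqref{TAIL}.

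Truncate $\varphi$ at an exponentially large level, and use Lemma \ref{CONTRACT}(2) and \eqref{TAIL}. With $c_n=\int\varphi\,d\nu_n$, we obtain
\[
\|\Lambda^n\varphi-c_n\|_{L^1}\le C\rho^n .
\]
The function $\Lambda^n\varphi$ is a difference of two $\omega$-psh functions, so $\Lambda^n\varphi-c_n$ is bounded in $L^4$. By interpolation it is exponentially small in $L^3$. Since $\nu_1$ has density in $L^{3/2}$, it follows that $|c_{n+1}-c_n|\le C\rho^n$.

Hence $\nu_n$ converges to a probability measure $\mu_r$. Approximating $\varphi$ from above by smooth functions gives $|\int\varphi\,d(\nu_n-\mu_r)|\le C\rho^n$. This proves part (3) of Theorem \ref{MAIN}, and shows that $\mu_r$ is adapted.

We have $f^*\mu_r=2\mu_r$, so $\mu_r$ is invariant and has entropy at least $\log2$. By \cite{DS}, both this entropy and the topological entropy equal $\log2$. For smooth $\varphi$, the functions $|\Lambda^n\varphi-c_n|$ are uniformly bounded differences of $C\omega$-psh functions, and they tend to zero in $L^1$. Comparing $\mu_r$ with $\nu_m$ for large fixed $m$ shows that they tend to zero in $L^1(\mu_r)$. Thus $\mu_r$ is mixing.

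\subsection{The saddle measure}
The function $\varphi_0=-\Lambda b$ is a potential of $\Lambda\omega$. It is H\"older continuous except for a logarithmic pole at $q$. Put $c_0=\int\varphi_0\,d\mu_r$ and
\[
G_n=\Lambda^n\varphi_0-c_0,\qquad w_n=\sum_{j<n}G_j,\qquad S_n=\Lambda^n\omega=\omega+dd^cw_n .
\]
By the above, $w_n$ converges in $L^1$ to a potential $w^-$ of a current $S^-\in\mathcal S$. Let $\mu_s=S^-\wedge T$. By Lemma \ref{GREEN}(1), it is the limit of the measures $\mu_n=\frac1n\sum_{i<n}S_i\wedge T_{n-i}$ of Theorem \ref{DTV}.

\begin{lemm}\label{POINTWISE}
For all $z$ and $r$, we have $|G_n(z)|\le C\rho^nU_n(z)$ and $\int G_n\,\beta_{z,r}^2\le C\rho^nU_n(z)$.
\end{lemm}

\begin{proof}
Let $\varphi=\max(\varphi_0,-M)$ and $r_0=e^{-M^2}$. For $r\ge r_0$, Lemma \ref{CONTRACT}(2) and \eqref{TAIL} give
\[
\Bigl|\int\Lambda^n\varphi\,\beta_{z,r}^2-c_0\Bigr|\le CM^3\rho^n+\poly(n)/M .
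\]
By Lemma \ref{GOOD}, the oscillation of $\Lambda^n\varphi$ on $B(z,r_0)$ is at most $CU_n(z)/M$. Finally, $\varphi\ge\varphi_0$ and $\Lambda^n(\varphi-\varphi_0)\le C\Lambda^{n+1}(b^2)/M$. Taking $M=\rho^{-n/4}$ gives both claims.
\end{proof}

\begin{lemm}\label{ADAPTED}
The measure $\mu_s$ is invariant and adapted, and it has entropy $\log2$.
\end{lemm}

\begin{proof}
\emph{The indeterminate points.} Let $p\in I$. By (T1) and Lemma \ref{POINTWISE}, the numbers $w_i(p)$ are bounded. Moreover $\int w_i\beta_{p,r}^2-w_i(p)\to0$ as $r\to0$, uniformly in $i$, since each $G_j$ is continuous at $p$. By Jensen's formula, $\dist(\cdot,p)^{-2}$ is uniformly integrable with respect to the measures $|S_i|$. The first inequality of Lemma \ref{GREEN}(3), which also holds for $S_i$, now bounds $\|d\gamma_m\|_{S_i}$ uniformly in $i$ and $m$.

With $\psi_M=\max(D_I-M,0)$, it follows that
\[
\int\psi_M\,S_i\wedge T_m\le\int\psi_M\,d|S_i|+\|d\psi_M\|_{S_i}\|d\gamma_m\|_{S_i}\longrightarrow0
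\]
as $M\to\infty$, uniformly in $i$ and $m$. So Theorem \ref{DTV} applies. It gives invariance and entropy $\log2$, and $D_I$ is $\mu_s$-integrable.

\emph{The collapsed line.} We have $D_E\le b+D_I+C$, so $D_E$ is integrable by Lemma \ref{HAT}.

\emph{The critical conic.} By invariance it suffices to integrate $D_B$. Let $m$ and $m_n$ be the restrictions of $T$ and $T_n$ to $B$. Regularizing $w^-$ and integrating by parts gives $\int D_B\,d\mu_s\le C-\int w^-dm$. Since $w^-\ge\limsup w_n$, it is enough to show that $\sum_n|\int G_n\,dm|<\infty$.

By (T1) and Lemma \ref{GREEN}(3), the gradient of $\gamma-\gamma_n$ on $B$ has $L^2$ norm at most $\poly(n)2^{-n/2}$. Also $|\gamma_n|\le\poly(n)$ on $B$. Indeed, the product of $Q(Az_j)$ over all branches is an equation of $f^j(B)$. On the unit sphere it is at most $C^{j2^j}$, and at the points of $I$ it is at least $\exp(-\poly(j)2^j)$. So $D_I\circ f^j\le\poly(j)2^j$ on $B$.

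Identify $B$ with $R$ by means of $f$, so that $G_{n+1}$ on $B$ becomes $G_n$ on $R$. By (T2), the functions $G_n$ and $V=(\Lambda^{n+1}b^2)^{1/2}$ have $W^{1,2}(R)$ norm at most $\poly(n)$. Hence $|\int G_n\,d(m-m_n)|\le\poly(n)2^{-n/2}$.

Since $m_n$ has a potential bounded by $\poly(n)$, we have $\int V^2dm_n\le\poly(n)$. For the same reason $\int\Lambda^jD\,dm_n\le\poly(n)$ for $j\le n$, because $dd^c\Lambda^jD$ has bounded mass on $R$. So Lemma \ref{POINTWISE} gives $\int|G_n|\,dm_n\le\poly(n)\rho^n$, and the series converges.
\end{proof}

\subsection{Lyapunov exponents}

\begin{lemm}\label{EXPONENTS}
Let $\mu$ be an adapted ergodic measure of entropy $\log2$. If $\chi_2\ge0$, then $\chi_2>0$ and $\int\kappa\circ h\,d\mu=0$. Moreover, $\mu_r$ has $\chi_2>0$.
\end{lemm}

\begin{proof}
Suppose that $\chi_2\ge0$. Take a set of backward orbits, of measure at least $1/2$, on which Lemma \ref{PESIN}, Birkhoff's theorem for $\kappa\circ h$, and the Brin--Katok formula hold uniformly. Cover $\CP^2$ by $Ce^{4\ve n}$ balls of radius $\frac14e^{-\ve n}$. A branch of $f^{-n}$ following one of these orbits maps the corresponding ball into a Bowen ball of length $n$. So over one of the balls there are at least $2^ne^{-C\ve n}$ distinct branches of this kind, all defined on the doubled ball.

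Along these branches, the average of $\kappa\circ h$ is close to $\int\kappa\circ h\,d\mu$. By \eqref{AZUMA}, which holds for every $s$, only an exponentially small proportion of all branches have average bounded away from zero. As $\ve$ is arbitrary, the integral vanishes.

If $\chi_2=0$, each of these branches has derivative of norm $e^{o(n)}$ at a point of the ball. By the submean inequality, the mean in Lemma \ref{CONTRACT}(1) over the doubled ball is at least $e^{-C\ve n}$. This is false for small $\ve$.

Finally, suppose that $\mu_r$ has $\chi_2<0$. Its backward orbits are those of the Markov chain. So for large $n$ there is a point at which at least half of the branches satisfy Lemma \ref{PESIN}. This contradicts Lemma \ref{CONTRACT}(1) with $r=e^{(\chi_2-\ve)n}$ in the same way.
\end{proof}

Thus every adapted ergodic measure of entropy $\log2$ is hyperbolic. Approximate $S^-$ by smooth currents in Proposition \ref{DECAY}. This gives $\int W_n\,d\mu_s\le2e^{-sn/2}$, so almost every ergodic component of $\mu_s$ gives $\kappa\circ h$ a negative integral. These components are adapted and have entropy $\log2$. By Lemma \ref{EXPONENTS}, they are of saddle type.

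\subsection{Counting periodic points}
Let $\mu$ be an adapted ergodic measure of entropy $\log2$, and apply Theorem \ref{CODING}. The Markov shift has at most $2^{n+1}+1$ points of period $n$. So its entropy is $\log2$, and $\mu$ lifts to its measure of maximal entropy. The shift is therefore positive recurrent \cite[Ch.~7]{Ki}. If its period is $k$, then $2^{-n}$ times the counting measure on the coded points of period $n$ converges to $k\mu$ along multiples of $k$.

Given distinct such measures $\mu_1,\dots,\mu_l$, let $n$ run through the common multiples of their periods $k_i$. Every limit of $2^{-n}\sum_{f^nx=x}\delta_x$ has mass $2$ and dominates each $k_i\mu_i$. These measures are mutually singular, so $\sum k_i\le2$.

We already have the repelling measure $\mu_r$ and the saddle components of $\mu_s$. It follows that $\mu_s$ is ergodic, that there is no third measure, and that both periods are $1$. In particular both measures are mixing. The two codings provide $(1+o(1))2^n$ points of ${\rm Rep}_n$ and $(1+o(1))2^n$ points of ${\rm Sad}_n$, equidistributed to $\mu_r$ and $\mu_s$. Only $o(2^n)$ fixed points remain. This proves (1) and (2) for every typical $A$, and Proposition \ref{TYPICAL} completes the proof. \qed

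\end{document}
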